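# Smoothing transverse special Lagrangian intersections: a sharp criterion and the local moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact special Lagrangian of dimension $n\ge3$ with transverse double points. We determine all special Lagrangian integral cycles near $M$, for all nearby almost Calabi–Yau structures. They are parametrized by $H^1(M;\mathbb R)$ and a polyhedron of nonnegative flows on a directed graph. This replaces D. Lee's sufficient condition for smoothing $M_1\cup M_2$ by a necessary and sufficient one.

## 1. Introduction

Let $X$ be a compact connected $2n$-manifold, $n\ge3$. An *almost Calabi–Yau structure* $\sigma=(J,\omega,\Omega)$ is a Kähler structure with a holomorphic volume form. It is *Calabi–Yau* if $\omega^n/n!=(-1)^{n(n-1)/2}(i/2)^n\Omega\wedge\bar\Omega$. In either case $\operatorname{Re}\Omega$ is a calibration for a metric conformal to the Kähler metric. A *special Lagrangian (SL) cycle* is an integral $n$-cycle calibrated by $\operatorname{Re}\Omega$, with no regularity assumed. Structures carry the $C^\infty$ topology and cycles the flat topology.

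Fix $\sigma_0$ and a compact SL immersion $\iota:M\to X$ that is an embedding apart from finitely many transverse double points. At a double point $p$ there are unitary coordinates on $T_pX$ in which $\Omega_0=\lambda_p\,dz$, where $\lambda_p>0$ and $dz=dz_1\wedge\dots\wedge dz_n$, and the tangent planes are
$$P_0=\mathbb R^n,\qquad P_1=\operatorname{diag}(e^{i\phi_1},\dots,e^{i\phi_n})\mathbb R^n,\qquad \phi_l\in(0,\pi),\quad \sum\phi_l=q\pi. \tag{1}$$
Both planes are oriented by $\operatorname{Re}dz$. Exchanging them replaces the integer $q$ by $n-q$. The *angle criterion* of [Le] says that $q\in\{1,n-1\}$. It always holds when $n=3$.

Define a directed graph as follows. Its vertices $v\in V$ are the components $M_v$ of $M$. Its edges $e\in E$ are the double points satisfying the angle criterion. At an edge we order the sheets so that $q=1$, and direct the edge from the sheet $P_0$ to the sheet $P_1$. For $A\in\mathbb R^E$ put
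$$(\partial A)_v=\sum_{e\text{ out of }v}A_e-\sum_{e\text{ into }v}A_e,\qquad I_v(\sigma)=\int_{M_v}\operatorname{Im}\Omega .$$

### Previous results

Butscher [B] and Y.-I. Lee [YL] smoothed double points by gluing in Lawlor necks [La], for manifolds with boundary and for connected $M$ respectively.

D. Lee [Le] treated $M_1\cup M_2$ with one intersection point satisfying the angle criterion. He found smoothings in nearby Calabi–Yau structures in two cases:

- the holonomy is $SU(n)$ and $[M_1]/\mathrm{Vol}(M_1)-[M_2]/\mathrm{Vol}(M_2)$ does not annihilate $H^{n-1,1}(X)$;
- $X$ is a torus and $M_1$ is flat.

Joyce [J2, §9] treated general graphs and families $\sigma_s$ under the balancing condition $I(\sigma_s)=t^n\partial A$. Here $A>0$ is fixed, so the necks have comparable sizes. He assumes $|s|\le t^{\kappa+n/2}$ for some $\kappa>1$. He remarks that this can be relaxed, and the one-point case is sometimes quoted without it [St]. Imagi [I3] glues for $|s|<t^\theta$ with any $\theta>2$. He also proves that balancing is necessary, to leading order, for smooth families assumed to converge at a power rate to prescribed necks.

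Joyce conjectured that the connected sum of two SL homology 3-spheres exists on only one side of the wall where their phases agree [J1, Conjecture 6.5]. Imagi proved a uniqueness theorem for the connected sum of flat 3-tori [I1], and surjectivity of gluing for a different singularity [I2]. For uniqueness within a Hamiltonian isotopy class see [TY].

In $\mathbb C^n$, Lawlor necks were characterized among exact SL submanifolds by Imagi, Joyce and Oliveira dos Santos [IJO]; see also [LS]. Li and Wang [LW] recently characterized them among stationary integral cycles. Their theorem covers $q\in\{1,n-1\}$, and they leave the other area-minimizing pairs of planes to future work. Liu [Liu] proved persistence of transverse intersections of area minimizers under a different angle hypothesis.

### New results

Let $\mathcal M$ be the space of pairs $(\sigma,L)$, where $L$ is an SL cycle for the almost Calabi–Yau structure $\sigma$. Let
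$$\mathcal P=\big\{(\sigma,h,A):\ h\in H^1(M;\mathbb R),\ A\in[0,\infty)^E,\ \iota^*[\omega]=0,\ I(\sigma)=\partial A\big\}.$$

**Theorem 1.** *There is a homeomorphism $(\sigma,L)\mapsto(\sigma,h,A)$ from a neighbourhood of $(\sigma_0,M)$ in $\mathcal M$ onto a neighbourhood of $(\sigma_0,0,0)$ in $\mathcal P$.*

*The cycle $L$ is a smooth immersed submanifold of multiplicity one. It is the connected sum of $M$ at the edges with $A_e>0$, with a Lawlor neck of scale $A_e^{1/n}$ at $e$. It has one transverse double point near each remaining double point of $M$, and is otherwise embedded.*

**Corollary 2.** *Suppose $\iota(M)$ is connected. Let $\mathcal N$ be a sufficiently small neighbourhood of the cycle $M$, and let $\sigma$ be sufficiently close to $\sigma_0$, depending on $\mathcal N$. Then $\mathcal N$ contains an embedded SL submanifold for $\sigma$ if and only if:*

1. *every double point satisfies the angle criterion;*
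2. *$\iota^*[\omega]=0$ and $\sum_vI_v(\sigma)=0$;*
3. *$\sum_{v\in V'}I_v(\sigma)>0$ for every nonempty proper subset $V'\subset V$ that no edge enters from outside.*

For example, take two components with $b_1=0$ meeting in a single edge from $M_1$ to $M_2$, and assume condition 2. If $I_1>0$, there is exactly one nearby SL cycle, and it is a smooth connected sum. If $I_1=0$, there is exactly one, and it is singular. If $I_1<0$, there is none. This gives the nonexistence assertion of Joyce's conjecture among all nearby integral cycles.

Now let $\sigma_0$ be Calabi–Yau, with any holonomy. Call $M$ *regularizable* if there are Calabi–Yau structures $\sigma_j\to\sigma_0$ with $[\omega_j]=[\omega_0]$, and embedded SL submanifolds $L_j\to M$ for $\sigma_j$. Let $S$ be the germ of the locus in the Kuranishi space where $[\omega_0]$ has type $(1,1)$. Let $\Omega_s$, $s\in S$, be a holomorphic family of holomorphic volume forms.

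**Theorem 3 (sharp form of Lee's theorem).** *Let $M_1,M_2$ be connected compact embedded SL submanifolds with nonempty transverse intersection. Then $M_1\cup M_2$ is regularizable if and only if both of the following hold:*

1. *every intersection point satisfies the angle criterion;*
2. *there are edges in both directions, or the period ratio $\mathcal R(s)=\int_{M_1}\Omega_s\big/\int_{M_2}\Omega_s$ is nonconstant on $S$.*

*In that case the regularization can be taken to be a continuous path. If $h^{2,0}(X)=0$, as for holonomy $SU(n)$, the same criterion holds when the Kähler class is allowed to vary.*

Lee's cohomological hypothesis is the condition $d\mathcal R(0)\ne0$.

**Corollary 4.**

(a) *Let $X$ be a Calabi–Yau torus or a Calabi–Yau complete intersection in projective space. If $M_1,M_2$ as above meet at exactly one point, then $M_1\cup M_2$ is regularizable if and only if the angle criterion holds.*

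(b) *In a Calabi–Yau threefold, every compact SL with transverse double points is regularizable.*

Theorem 1 goes beyond the results cited above in three ways.

- **Existence** holds with no relation among the neck sizes, or between them and the size of the deformation, other than balancing.
- **Uniqueness and completeness** hold among all nearby integral cycles.
- **The angle criterion is necessary:** a double point that violates it can never be smoothed.

We use the preprint [LW] for the classification in $\mathbb C^n$ when $q=1$. The cases $2\le q\le n-2$ are proved here. Standard results on currents, including Allard's theorem, are used as in [Si], and elliptic estimates as in [GT].

## 2. Cycles asymptotic to two planes

Let $P_0,P_1$ be as in (1). The *graph of $\nabla u$* over a Lagrangian plane $P$ is $\{x+i\nabla u(x):x\in P\}$.

If $q=1$, the Lawlor necks asymptotic to $P_0\cup P_1$ are the dilates of one embedded SL cylinder [La; IJO, Example 3.9],
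$$N=\Big\{\big(x_le^{i\psi_l(y)}\sqrt{a_l^{-1}+y^2}\big)_{l=1}^n:\ x\in S^{n-1},\ y\in\mathbb R\Big\}.$$
Here $a_l>0$, and $\psi_l$ increases from $0$ to $\phi_l$. The ends are graphs of $\nabla w_k$ over $P_k$, $k=0,1$, with $|D^mw_k|=O(|x|^{2-n-m})$.

For $y\ll0$, the sphere at height $y$ bounds a solid ellipsoid of phase $\sum\psi_l(y)\in(0,\pi/2)$, which we orient like $P_0$. The integral of $\operatorname{Im}dz$ over it is therefore **positive**. This integral is the *flux* of the neck. Dilation by $t$ multiplies it by $t^n$.

**Theorem 5.** *Let $T$ be an SL cycle in $\mathbb C^n$. Suppose that outside a compact set it is the sum of graphs of $\nabla u_k$ over $P_0$ and $P_1$, with $\nabla u_k$ bounded and $D^2u_k\to0$ at infinity.*

(a) *If $q=1$, then $T$ is a translate of $P_0+P_1$, or of $tN$ for some $t>0$.*

(b) *If $2\le q\le n-2$, then $T$ is a translate of $P_0+P_1$.*

Part (a) is a case of [LW, Theorem 1.1]. That theorem gives the same conclusion for any stationary integral cycle whose blow-downs converge to $P_0+P_1$ as currents and as varifolds.

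For (b) we use a second calibration, an idea that also appears in [LW, §2.2]. We build it from Nance's quaternionic forms [N] and Morgan's torus lemma (see [H]), whose proof we include.

**Lemma 6.** *If $2\le q\le n-2$, there is a constant calibration $\varphi$ whose only calibrated planes are $P_0$ and $P_1$.*

*Proof.* Write $\mathbb C^n=V_1\oplus\dots\oplus V_n$ with $V_l=\mathbb R^2$. A *torus form* is an element of $V_1^*\otimes\dots\otimes V_n^*\subset\Lambda^n$. The *torus planes* are
$$\xi(\theta)=\bigwedge_l(\cos\theta_l\,\partial_{x_l}+\sin\theta_l\,\partial_{y_l}).$$
Thus $P_0=\xi(0)$ and $P_1=(-1)^q\xi(\phi)$.

*Step 1: the torus lemma.* We show that a nonzero torus form $\varphi$ attains its comass $m$ on a torus plane. We also show that if only finitely many torus planes are maximizers, then there are no other maximizers.

By the singular value decomposition, any unit simple $n$-vector can be written as
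$$\xi=(\cos a\,e_1+\sin a\,f_1)\wedge(\cos b\,e_2+\sin b\,f_2)\wedge\zeta,\qquad \zeta=f_3\wedge\dots\wedge f_n .$$
Here $a,b\in[0,\pi/2]$, the $e_l$ are orthonormal in $V_1$, and the $f_l$ are orthonormal in $V_1^\perp$. Then
$$\varphi(\xi)=\cos a\sin b\;\varphi(e_1\wedge f_2\wedge\zeta)+\sin a\cos b\;\varphi(f_1\wedge e_2\wedge\zeta)\le m\sin(a+b).$$
If $\xi$ is a maximizer, then either it contains a line of $V_1$, or both planes on the right are maximizers. In the second case the bilinear form $\varphi(e\wedge f\wedge\zeta)$ on $V_1\times\operatorname{span}(f_1,f_2)$ has both singular values equal to $m$. Then every line of $V_1$ lies in a maximizer.

If a maximizer contains a unit vector $e\in V_1$, induction applied to $e\lrcorner\varphi$ gives a maximizing torus plane containing $e$. This proves the first assertion. If there are only finitely many maximizing torus planes, the second case cannot occur. Every maximizer then contains a line of $V_1$, and likewise of each $V_l$, so it is a torus plane.

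*Step 2: Nance forms.* Given unit imaginary quaternions $u_1,\dots,u_n$, define a torus form by
$$\varphi_u(\xi(\theta))=\operatorname{Re}\big(e^{u_1\theta_1}\cdots e^{u_n\theta_n}\big).$$
By Step 1 it is a calibration. It calibrates $P_0$, and it calibrates $P_1$ if $\prod e^{u_l\phi_l}=(-1)^q$. We claim that this equation has a solution with $u_1,u_2$ linearly independent and $e^{u_1\phi_1}e^{u_2\phi_2}\in\mathbb C$.

Let $a,b\in(0,\pi)$. As $u,u'$ range over independent unit imaginary quaternions,
$$\operatorname{Re}(e^{ua}e^{u'b})=\cos a\cos b-\langle u,u'\rangle\sin a\sin b$$
takes all values slightly greater than $\cos(a+b)$. Unit quaternions with equal real parts are conjugate. So for small $t>0$ we can arrange
$$e^{ua}e^{u'b}=e^{i(a+b-t)}\ \text{ if }a+b\le\pi,\qquad e^{ua}e^{u'b}=e^{i(a+b+t)}\ \text{ if }a+b\ge\pi .$$

Suppose $\phi_1+\phi_2\le\pi$. Since $q\ge2$, there is a first index $r\ge4$ with $\phi_3+\dots+\phi_r\ge\pi$. Apply the first formula to $(\phi_1,\phi_2)$. Apply the second, with the same $t$, to $(\phi_3+\dots+\phi_{r-1},\phi_r)$, taking $u_3=\dots=u_{r-1}$. Put $u_l=i$ for $l>r$. The total product is $e^{iq\pi}$, as required.

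If $\phi_1+\phi_2>\pi$, apply this construction to the angles $\pi-\phi_l$, using $n-q\ge2$, and then negate all the $u_l$. This proves the claim.

*Step 3: averaging.* Let $\tilde u$ be obtained from $u$ by conjugating $u_1$ and $u_2$ by $i$. Then $\varphi_{\tilde u}$ also calibrates $P_0$ and $P_1$.

If both forms calibrate $\xi(\theta)$, then $g_\theta=e^{u_1\theta_1}e^{u_2\theta_2}$ commutes with $i$. So its imaginary part
$$\sin\theta_1\cos\theta_2\,u_1+\cos\theta_1\sin\theta_2\,u_2+\sin\theta_1\sin\theta_2\,u_1\times u_2$$
is a real multiple of $\operatorname{Im}g_\phi\ne0$. Comparing coefficients gives $(\theta_1,\theta_2)\equiv(0,0)$ or $(\phi_1,\phi_2)$ modulo $\pi$.

Repeat the construction for every pair of indices, reordering the factors, and let $\varphi$ be the average of all the forms obtained. It calibrates exactly two torus planes, $P_0$ and $P_1$. Step 1 finishes the proof. ∎

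*Proof of Theorem 5(b).* Each component $y$ of $\nabla u_k$ is a bounded solution of an equation $g^{lm}y_{lm}=0$, with $g^{lm}\to\delta^{lm}$ at infinity. By Harnack's inequality and the maximum principle, $y$ has a limit at infinity. Since the planes are transverse, we can translate $T$ so that all these limits vanish.

For $\mu=n-9/4$, the function $|x|^{-\mu}$ is a supersolution far out. The maximum principle and interior estimates give
$$|\nabla u_k|+|x||D^2u_k|=O(|x|^{-\mu}).$$

Let $T_R$ be $T$ with both ends truncated at $|x|=R$. By cutting off $\nabla u_k$, fill its two boundary spheres with graphs $D_k$ over $\{|x|\le R\}\subset P_k$ of slope $O(R^{-\mu-1})$.

The closed form $\gamma=\operatorname{Re}dz-\varphi$ is nonnegative on $T$. As a function on the Grassmannian, it vanishes together with its differential at $P_k$, because both calibrations are maximal there. Hence
$$0\le T_R(\gamma)=D_0(\gamma)+D_1(\gamma)=O(R^{n-2\mu-2})=O(R^{5/2-n})\to0 .$$
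So $\varphi$ calibrates $T$. By Lemma 6, $T=\mu_0\vec P_0+\mu_1\vec P_1$ for some measures $\mu_0,\mu_1$.

Use linear coordinates adapted to $P_0\oplus P_1$. Test $\partial T=0$ against $(n-1)$-forms involving only the differentials of the $P_k$ coordinates. This shows that $\mu_k$ is invariant under translations along $P_k$.

Each end is connected and smooth, so its tangent plane is constant and it lies in $P_k$. Thus $\mu_k$ equals the area measure of $P_k$ outside a compact set, and by invariance everywhere. ∎

## 3. Coordinates, invariants and models

### 3.1 Coordinates

At each double point $p$ choose a Darboux chart, tangent to the coordinates (1), in which $M$ is $P_0\cup P_1$. Rescale all structures by $(\omega,\Omega)\mapsto(R^2\omega,R^n\Omega)$ with $R$ large. We may then assume that the charts are disjoint balls $B_p(5)$, on which $\sigma_0$ is as close as we wish to a constant structure. We measure lengths in a fixed metric that is Euclidean in the charts.

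Choose a Weinstein immersion of a neighbourhood of the zero section of $T^*M$ that equals $(x,\xi)\mapsto x+i\xi$ over $\{x\in P_k:|x|\le4\}$. We use it to speak of graphs of 1-forms over $M$, and write $\pi$ for the projection to $M$. Let $M^r$ be $M$ with all the discs $\{x\in P_k:|x|<r\}$ removed.

Let $U$ be the union of the balls $B_p(1)$ and a thin Weinstein tube. We may assume that $\bar U$ lies inside a regular neighbourhood of $\iota(M)$. The second cohomology of that neighbourhood is $H^2(M)$. So for $\sigma$ near $\sigma_0$ with $\iota^*[\omega]=0$, Moser's argument gives an embedding $\Psi_\sigma:\bar U\to X$ with $\Psi_\sigma^*\omega=\omega_0$. It depends continuously on $\sigma$ and is the inclusion at $\sigma_0$. Put
$$\beta_\sigma=\Psi_\sigma^*\operatorname{Im}\Omega,\qquad \beta_0=\operatorname{Im}\Omega_0,\qquad\beta_p=\lambda_p\operatorname{Im}dz .$$

We study $\omega_0$-Lagrangians on which a closed $n$-form $\beta$ vanishes. Allowing forms $\beta$ that do not come from complex structures will make a continuity method possible.

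Let $\xi_p$ be the radial primitive of $\beta_0-\beta_p$ in the chart. It restricts to zero on $P_0$ and $P_1$. Let $\chi_p$ be a cutoff equal to $1$ on $B_p(3)$ and supported in $B_p(4)$. Put
$$\beta_\flat=\beta_0-\sum_pd(\chi_p\xi_p),\qquad \mathcal K=\{(1-\tau)\beta_\flat+\tau\beta_0:0\le\tau\le1\}.$$
Every form in $\mathcal K$ is closed, vanishes on $M$, and equals $\beta_p$ at $p$. By our rescaling, it is as $C^0$-close to $\beta_0$ as we wish. All forms $\beta$ below are closed and $C^\infty$-close to $\mathcal K$.

### 3.2 Invariants

Let $L$ be a Lagrangian cycle on which $\beta$ vanishes. Suppose it consists of the graph of a small closed 1-form $\alpha$ over $M^{1/4}$, together with pieces in the balls $B_p(1/2)$. Since $n\ge3$, we can define
$$h(L)=[\alpha]\in H^1(M^{1/4};\mathbb R)=H^1(M;\mathbb R).$$

Cap the boundary spheres of the graph by discs $D_{p,k}\subset B_p(1)$, oriented like $P_k$. Define the *flux*
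$$A_p(L)=\int_{D_{p,0}}\beta .$$
By Stokes' theorem it can be computed from any sphere that is homologous to $\partial D_{p,0}$ in $L\cap B_p(1)$.

The piece of $L$ near $p$ has the same boundary as $D_{p,0}+D_{p,1}$, so $\int_{D_{p,1}}\beta=-A_p(L)$. The capped graph over $M_v$ is homologous to $M_v$. Hence, if the flux vanishes at the double points that are not edges,
$$\int_{M_v}\beta=(\partial A(L))_v\qquad\text{for all }v. \tag{2}$$

### 3.3 Models

For each edge let $N_e$ be the Lawlor neck with flux $1$ for $\beta_e$. Fix a smooth field $\nu$ of $n$-planes transverse to $N_e$ that equals $iP_k$ far out on the $k$-th end. Choose closed representatives $\hat h$ of the classes $h\in H^1(M;\mathbb R)$, linear in $h$ and supported in $M^3$.

For small $h$ and small $A\in[0,\infty)^E$, put $t_e=A_e^{1/n}$ and $E_+=\{e:A_e>0\}$. Define a Lagrangian immersion $G=G_{h,A}:N_A\to U$ as follows. Start from the graph of $\hat h$. At each $e\in E_+$, replace the two planes by $t_eN_e$, and cut off the potentials of its ends over $2\le|x|\le3$. Thus $N_A$ is the connected sum of $M$ at $E_+$.

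Extend $\nu$ over $N_A$ by the cotangent fibres. Let $\rho=\min(1,|G|)$ on the inserted necks, and $\rho=1$ elsewhere. For small $c=(c_e)_{e\in E_+}$ with $c_e\in\mathbb C^n$, let $\Theta_c$ be the diffeomorphism $z\mapsto z+\chi(z)c_e$ on each $B_e(1)$, extended by the identity. Here $\chi$ is a fixed cutoff supported in $B(1)$ and equal to $1$ on $B(3/4)$.

**Definition.** A cycle $L$ is *$\eta$-close to $G_{h,A}$* if it is parametrized by $\Theta_c\circ(G+Y)$, where $Y$ is a smooth section of $\nu$ and
$$|c|\le\eta,\qquad |Y|/\rho+|\nabla Y|\le\eta .$$
The addition takes place in the chart or in the cotangent fibres.

The centre $c_e$ may be much larger than the neck size $t_e$. For small $\eta$, such an $L$ has the topology and the double points described in Theorem 1.

We use two small constants. The first, $\eta_1$, depends only on the planes and necks, and is fixed before the rescaling in §3.1. The second, $\eta_0\ll\eta_1$, is fixed after $U$.

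A *solution for $(\beta,h,A)$* is a Lagrangian $L$ that is $\eta_0$-close to $G_{h,A}$ and satisfies
$$\beta|_L=0,\qquad h(L)=h,\qquad A(L)=A.$$
A sequence of data $(\beta_j,h_j,A_j)$ is *null* if $(h_j,A_j)\to0$ and $\beta_j$ converges smoothly to some $\beta_\infty\in\mathcal K$.

### 3.4 Basic estimates

**Positivity.** Let $F_s$, $0\le s\le1$, be a homotopy between two immersions on which $\omega_0$ and $\beta$ vanish. By Cartan's formula, the forms
$$a=-\int_0^1F_s^*(\dot F_s\lrcorner\,\omega_0)\,ds,\qquad b=\int_0^1F_s^*(\dot F_s\lrcorner\,\beta)\,ds \tag{3}$$
are closed. For linear interpolation between the graphs of $\alpha$ and $\alpha'$, we have $a=\alpha'-\alpha$.

On an SL plane in $\mathbb C^n$, every vector $W$ satisfies
$$-(W\lrcorner\,\omega_0)\wedge(W\lrcorner\operatorname{Im}dz)=|W^\perp|^2\,\mathrm{vol}.$$
Suppose the homotopy moves points linearly along the fibres of $\nu$, with small velocity $W$. Suppose also that the $dF_s$ stay sufficiently close to a parametrization of an SL plane. Since $\nu$ is uniformly transverse, continuity gives a fixed $\kappa>0$ with
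$$a\wedge b\ge\kappa|W|^2\,\mathrm{vol}. \tag{4}$$

**Regularity.** In a chart, suppose $\beta$ vanishes on the graph of $\nabla u$ over an affine SL plane, with $|D^2u|\le\eta_1$. This equation is a perturbation of $\operatorname{Im}\det(I+iD^2u)=0$. Differentiating it shows that each component $y$ of $\nabla u$ satisfies
$$g^{lm}y_{lm}=f,\qquad |g^{lm}-\delta^{lm}|\le C\eta_1,\qquad |f|\le\Lambda, \tag{5}$$
where $\Lambda$ depends only on a $C^1$ bound for $\beta$.

For small $\eta_1$, the $W^{2,2n}$ estimates for the Laplacian hold for (5) by perturbation. They give interior $C^{2,1/2}$ bounds for $u$. Schauder theory then gives scale-invariant interior bounds on all higher derivatives. The same argument applies to $C^1$-small graphs over $M$ outside the charts. We call these bounds the *interior estimates*.

The next lemma prevents tangent planes from drifting across a long annulus.

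**Lemma 7.** *Let $0<8r\le s\le1$. Suppose $y$ solves (5) on $\{r\le|x|\le s\}$, with $|y|\le|x|$ and $|Dy|\le1$. Suppose also that*
$$\epsilon:=\Lambda s+\sup_{s/2\le|x|\le s}\big(|y|/s+|Dy|+s|D^2y|\big)\le1 .$$
*Then $|y|/|x|+|Dy|\le C(\epsilon+r/|x|)$ for $2r\le|x|\le s$, where $C=C(n)$.*

*Proof.* Extend $g^{lm}$ by $\delta^{lm}$, and $f$ by $0$, over $B_r$. Solve $g^{lm}\hat y_{lm}=f$ in $W^{2,2n}(B_s)$ with $\hat y=y$ on $\partial B_s$. Then $|D\hat y|\le C\epsilon$.

The difference $w=y-\hat y$ solves the homogeneous equation on the annulus, vanishes on $\partial B_s$, and satisfies $|Dw|\le C$. Let $m=\max_{|x|=r}|w|$. Since $n\ge3$ and $\eta_1$ is small, $|x|^{-1/2}$ is a supersolution. So $|w|\le m(r/|x|)^{1/2}$.

Comparing the radii $r$ and $4r$ gives $m\le m/2+Cr$. Hence $|w|\le Cr$, and so $|\hat y|\le Cr$ on $\partial B_r$. The gradient bound for $\hat y$ now gives $|y|\le C(r+\epsilon|x|)$. The interior gradient estimate for (5) completes the proof. ∎

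## 4. Every nearby cycle is close to a model

**Proposition 8.** *Consider either of the following sequences:*

(a) *SL cycles $L_j$ with $(\sigma_j,L_j)\to(\sigma_0,M)$ in $\mathcal M$;*

(b) *solutions $L_j$ for a null sequence $(\beta_j,h_j,A_j)$.*

*In case (a), $\iota^*[\omega_j]=0$ for large $j$. Pull back by $\Psi_{\sigma_j}$ and put $\beta_j=\beta_{\sigma_j}$, $h_j=h(L_j)$ and $A_j=A(L_j)$. Then for large $j$ the flux is nonnegative at the edges and zero at the other double points, and the data form a null sequence.*

*In both cases $L_j$ is $o(1)$-close to $G_{h_j,A_j}$.*

*Proof.* It suffices to prove this along a subsequence of any given subsequence, so we pass to subsequences freely.

*Step 1: $L_j\to M$ smoothly away from the double points.*

In case (a) the masses converge, because the cycles are calibrated. Monotonicity and Allard's theorem give Hausdorff convergence of the supports, and smooth convergence away from the double points. Thus $L_j$ contains an $\omega_j$-Lagrangian graph over $M^{1/4}$. The map $H^2(M)\to H^2(M^{1/4})$ is injective, so $\iota^*[\omega_j]=0$. Smooth convergence also gives $(h_j,A_j)\to0$.

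In case (b), let the centres converge and apply the interior estimates. The limit is the graph over $M$ of a closed 1-form with Lipschitz norm at most $C\eta_0$. This form is smooth off a finite set, and $\beta_\infty$ vanishes on its graph. Since $h_j\to0$, the form is exact, say $dw$.

Apply (3) to the graphs of $s\,dw$. Then $a=dw$, and $b$ is bounded and closed off the finite set. Stokes' theorem gives $\int_M dw\wedge b=0$, so $dw=0$ by (4). Both limiting sheets at $e\in E_+$ pass through the limiting centre, which is therefore $0$. The interior estimates now give the claim.

*Step 2: annuli.*

Fix a double point $p$. Call a pair $(c,r)$, with $|c|\le1/10$ and $0<r\le1/10$, *admissible* for $L_j$ if the following holds. In $\{r<|z|<1/2\}$, the cycle $L_j-c$ is the sum of graphs of $\nabla u_k$ over $P_0$ and $P_1$, where
$$|Du_k|/|x|+|D^2u_k|\le\eta_1\qquad\text{on }r/2\le|x|\le1/2 .$$

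Suppose $(c_j,r_j)$ is admissible and $r_j\to0$. The limit of the $k$-th graph lies in $P_0\cup P_1$ and has small slope over $P_k$, so it lies in $P_k$. Both limits pass through $\lim c_j$. Hence $c_j\to0$.

Apply Lemma 7 with $s=s_j\to0$ sufficiently slowly, and use Step 1 for $|x|\ge s_j/2$. This gives $\epsilon_j\to0$ such that
$$|Du_k|/|x|+|D^2u_k|\le\epsilon_j+Cr_j/|x|\qquad\text{for }2r_j\le|x|\le1/2 . \tag{6}$$
So any SL limit of $(L_j-c_j)/r_j$ satisfies the hypotheses of Theorem 5.

*Step 3: a dichotomy.* We show that one of the following holds along a subsequence.

- **Split case.** Near $p$, $L_j$ is a sum of two smooth graphs of small slope over full discs in $P_0$ and $P_1$.
- **Neck case.** The point $p$ is an edge $e$. There are admissible pairs $(c_j,r_j)$ with $r_j\to0$ such that $(L_j-c_j)/r_j\to c'+tN_e$ smoothly on compact sets, for some $c'$ and some $t>0$.

First consider (b). If no neck is inserted at $p$, we are in the split case. Otherwise let $t_j$ be the neck size and $c_j$ its centre. The pair $(c_j,Rt_j)$ is admissible for a fixed large $R$. By the interior estimates, the rescalings converge smoothly to an SL submanifold with nonzero flux. Theorem 5(a) gives the neck case.

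Now consider (a). Let $r_j^*$ be the infimum of the radii of admissible pairs. By Step 1, $r_j^*\to0$.

If $r_j^*=0$, take a limit of admissible pairs with $j$ fixed. This shows that near $p$ the cycle $L_j$ is a sum of two Lipschitz graphs of small slope meeting at one point. Each is calibrated and has no interior boundary, so each is smooth by Allard's theorem. This is the split case.

If $r_j^*>0$, choose an admissible pair with $r_j\le2r_j^*$. By monotonicity and compactness, $(L_j-c_j)/r_j$ converges to an SL cycle $T$ in $\mathbb C^n$. Theorem 5 applies to $T$.

Suppose $T$ is the translate of $P_0+P_1$ by $c'$. By Allard's theorem the convergence is smooth away from $c'$. We claim that $(c_j+r_jc',\,r_j/4)$ is admissible for large $j$. For $|x|\ge Rr_j$, with $R$ large and fixed, this follows from (6) and Step 1. For $r_j/8\le|x|\le Rr_j$ it follows from smooth convergence. But $r_j/4<r_j^*$, which is a contradiction.

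So $p$ is an edge and $T$ is a translated Lawlor neck. Allard's theorem gives smooth convergence, and we are in the neck case.

*Step 4: conclusion.*

In the split case the flux is zero, since each sheet is its own capping disc. The sheets converge smoothly to $P_0$ and $P_1$ by the interior estimates.

In the neck case, compute the flux on a sphere of radius comparable to $r_j$. This gives $A_e(L_j)/r_j^n\to t^n$. So the flux is positive. With $t_j=A_e(L_j)^{1/n}$ and $\tilde c_j=c_j+r_jc'$, we obtain
$$(L_j-\tilde c_j)/t_j\to N_e$$
smoothly on compact sets.

Use $\tilde c_j$ as the centre, and write $L_j$ as a graph $Y_j$ over the model. For any fixed large $R$, the quantity $|Y_j|/\rho+|\nabla Y_j|$ tends to zero where $\rho\le Rt_j$. By (6), it is at most $o(1)+C/R$ on the rest of the neck out to radius $1/2$. Away from the necks it tends to zero by Step 1 and the split case. Letting $R\to\infty$ completes the proof. ∎

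## 5. Uniqueness

Two solutions with the same data need not be graphs over each other, because their necks could be far apart compared with their size. We show that such a displacement produces a boundary term of the wrong sign.

**Proposition 9.** *If $L_j$ and $L_j'$ are solutions for the same null sequence, then $L_j=L_j'$ for large $j$.*

*Proof.* Suppose they differ along a subsequence. By Proposition 8, both are $o(1)$-close to the model, with centres $c_j$ and $c_j'$. We may assume $E_+$ is constant. For $e\in E_+$, write $d_j=|c'_{j,e}-c_{j,e}|$ and let $t_j$ be the neck size. After passing to a subsequence, each $e\in E_+$ is of one of two kinds.

- *Centred:* $d_j/t_j\to0$. Then $L_j'$ remains $o(1)$-close to the model when we replace $c'_{j,e}$ by $c_{j,e}$. We make this replacement.
- *Displaced:* $t_j/d_j\to\tau\in[0,\infty)$ and $(c'_{j,e}-c_{j,e})/d_j\to\mathbf v$, with $|\mathbf v|=1$.

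Fix a large number $K$. At each displaced edge, use coordinates centred at $c_{j,e}$, and remove the part of $L_j$ between the spheres $|x|=Kd_j$ on its two ends. Call the remaining manifold $\Sigma_j$.

Move $\Sigma_j$ into $L_j'$ linearly along the cotangent fibres. On the centred necks, move along the translated fibres of $\nu$ instead. These two prescriptions agree on the ends of the necks.

Let $W$ be the velocity. Then $|W|=o(1)$ and $|\nabla W|\le o(1)+O(K^{-n})$. So for large $K$ and $j$, the closed forms (3) satisfy (4).

The integral of $b$ over any neck sphere is, up to sign, the difference of the two fluxes. It is therefore zero.

Cut each centred neck along a sphere. Since $h(L_j)=h(L_j')$, we have $a=dw$ on each resulting piece. The jump of $w$ across a cut is constant, so the cuts contribute nothing to Stokes' formula. Thus
$$\kappa\int_{\Sigma_j}|W|^2\le\int_{\Sigma_j}a\wedge b=\int_{\partial\Sigma_j}w\,b . \tag{7}$$
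Adding a constant to $w$ on a boundary sphere does not change the right side.

Consider a displaced edge and rescale by $d_j^{-1}$. Near $|x|=K$, the two solutions converge in $C^1$ to $\tau N_e$ and $\tau N_e+\mathbf v$. Here $0\cdot N_e$ means $P_0\cup P_1$.

Let $i\ell_k$, with $\ell_k\in P_k$, be the component of $\mathbf v$ normal to $P_k$. On the $k$-th boundary sphere, the rescaled forms satisfy
$$d_j^{-2}a=\langle\ell_k,dx\rangle+O(K^{1-n})+o(1),$$
$$d_j^{-n}b=\lambda_e*\langle\ell_k,dx\rangle+O(K^{1-n})+o(1).$$
Up to an additive constant, $d_j^{-2}w=\langle\ell_k,x\rangle+O(K^{2-n})+o(1)$ there.

The spheres are oriented as boundaries of exterior regions. So this edge contributes
$$-\lambda_e\,d_j^{n+2}\Big[\big(|\ell_0|^2+|\ell_1|^2\big)\operatorname{vol}(B^n_1)\,K^n+O(K)+o(1)\Big]$$
to the right side of (7). Since $P_0\cap P_1=0$, we have $|\ell_0|^2+|\ell_1|^2>0$. The contribution is therefore negative when first $K$ and then $j$ are large.

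The left side of (7) is nonnegative, so there are no displaced edges. Then $\partial\Sigma_j=\emptyset$, and (7) gives $W=0$. This contradicts $L_j\ne L_j'$. ∎

## 6. Existence and the proof of Theorem 1

**Proposition 10.** *For every $(\sigma,h,A)\in\mathcal P$ sufficiently near $(\sigma_0,0,0)$, there is a solution for $(\beta_\sigma,h,A)$.*

*Proof.* The form $G_{h,A}^*\beta_\flat$ is supported where the model is a graph over $M^2$. Regard it as an $n$-form $f$ on $M$. It tends to zero smoothly as $(h,A)\to0$.

The form $\pi^*f$ on the tube is closed, and it extends by zero to $U$. Put $\beta^*=\beta_\flat-\pi^*f$. Then the model itself is a solution for $(\beta^*,h,A)$. Define
$$\beta^\tau=(1-\tau)\beta^*+\tau\beta_\sigma,\qquad0\le\tau\le1 .$$
By (2) at $\tau=0$, and the definition of $\mathcal P$ at $\tau=1$,
$$\int_{M_v}\beta^\tau=(\partial A)_v\qquad\text{for all }v\text{ and }\tau. \tag{8}$$

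As $(\sigma,h,A)\to(\sigma_0,0,0)$, the forms $\beta^\tau$ approach $\mathcal K$ uniformly in $\tau$. So by Proposition 8(b), if $(\sigma,h,A)$ is near enough, every solution for every $(\beta^\tau,h,A)$ is $\eta_0/2$-close to the model. Fix such a triple $(\sigma,h,A)$.

Let $\mathcal T$ be the set of $\tau$ for which a solution exists. It contains $0$. It is closed by the interior estimates, since the neck sizes are now fixed. We show that it is open.

Let $F:N_A\to U$ be a solution at $\tau_0$. Choose a sphere $S_e$ in each neck, and cut $N_A$ along these spheres into pieces $N_v$, $v\in V$. Let $\mathcal Z$ be the space of closed $C^{1,1/2}$ one-forms on $N_A$ that are exact on every $N_v$.

A Weinstein neighbourhood of $F$ assigns a Lagrangian immersion $F_a$ to each small $a\in\mathcal Z$. The change of $h$ on a loop is the symplectic area swept out by that loop. Hence $h(F_a)=h$.

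Let $A_e(a,\tau)$ be the integral of $\beta^\tau$ over a disc in $B_e(1)$ spanning $F_a(S_e)$, oriented as in §3.2. Put
$$\mathcal F(a,\tau)=\big(F_a^*\beta^\tau,\ (A_e(a,\tau)-A_e)_{e\in E_+}\big).$$
By Stokes' theorem and (8), this smooth map takes values in
$$\mathcal Y=\Big\{(g,B)\in C^{0,1/2}(\Lambda^nT^*N_A)\oplus\mathbb R^{E_+}:\ \int_{N_v}g+(\partial B)_v=0\ \text{ for all }v\Big\}.$$
This subspace has codimension $|V|$.

For $a=-F^*(W\lrcorner\,\omega_0)$, put $\star a=F^*(W\lrcorner\,\beta^{\tau_0})$. This is well defined because $F^*\beta^{\tau_0}=0$. As in (4), $a\wedge\star a$ is positive definite. The derivative of $\mathcal F$ with respect to $a$ is
$$\mathcal Da=\Big(d\star a,\ \Big(\int_{S_e}\star a\Big)_{e\in E_+}\Big).$$
If $\mathcal Da=0$, Stokes' theorem on the pieces gives $\int a\wedge\star a=0$, just as in (7). So $\mathcal D$ is injective.

Let $\hat{\mathcal Z}\cong C^{2,1/2}(N_A)\oplus\mathbb R^{E_+}$ be the space of piecewise primitives of elements of $\mathcal Z$. These are functions with constant jumps across the $S_e$. Consider
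$$\mathcal D\circ d:\hat{\mathcal Z}\to C^{0,1/2}(\Lambda^nT^*N_A)\oplus\mathbb R^{E_+}.$$
Up to an operator of finite rank, this is the direct sum of the scalar elliptic operator $d\star d$ and the identity of $\mathbb R^{E_+}$. So it has index zero.

Its kernel consists of the piecewise constant functions and has dimension $|V|$. Its image therefore has codimension $|V|$, and so equals $\mathcal Y$. Thus $\mathcal D:\mathcal Z\to\mathcal Y$ is an isomorphism.

The implicit function theorem solves $\mathcal F(a,\tau)=0$ for $\tau$ near $\tau_0$. The resulting immersions are smooth by elliptic regularity. They are $\eta_0$-close to the model because $F$ is $\eta_0/2$-close. Hence $\mathcal T$ is open, and $1\in\mathcal T$. ∎

*Proof of Theorem 1.* All spaces involved are metrizable, so our statements about sequences give statements about neighbourhoods.

By Proposition 8(a) and (2), the map
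$$\Pi(\sigma,L)=(\sigma,h(L),A(L))$$
is defined on an open neighbourhood $\mathcal U$ of $(\sigma_0,M)$ and takes values in $\mathcal P$. Every $L$ in $\mathcal U$ is a solution for its own data, so it has the structure stated in the theorem. The map $\Pi$ is continuous, because convergence in $\mathcal U$ implies smooth convergence of the graphs over $M^{1/4}$. By Proposition 9, it is injective after shrinking $\mathcal U$.

The solutions from Proposition 10, pushed forward by $\Psi_\sigma$, are Lagrangian with $\operatorname{Im}\Omega=0$ and $\operatorname{Re}\Omega>0$. So they are SL. By Proposition 8(b), they tend to $M$ as their parameters tend to $(\sigma_0,0,0)$. Choose a closed neighbourhood $\mathcal U'\subset\mathcal U$ of $(\sigma_0,M)$. Then $\Pi(\mathcal U')$ contains an open neighbourhood $\mathcal V$ of $(\sigma_0,0,0)$.

Finally, suppose $y_j\to y$ in $\mathcal V$. The corresponding cycles have mass $\int_M\operatorname{Re}\Omega_j$, which is bounded. By the compactness theorem for integral currents, every subsequence of $\Pi^{-1}(y_j)$ has a limit point in $\mathcal U'$. By continuity and injectivity, this point is $\Pi^{-1}(y)$. So $\Pi:\Pi^{-1}(\mathcal V)\to\mathcal V$ is a homeomorphism. ∎

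## 7. The smoothing criteria

*Proof of Corollary 2.* By Theorem 1, a nearby embedded SL exists exactly when every double point is an edge, $\iota^*[\omega]=0$, and $I=\partial A$ for some small $A$ with all entries positive.

Smallness is no restriction when $I$ is small. Indeed, suppose $I=\partial A$ with $A>0$. By subtracting directed cycles, write $A=A'+A''$, where $A',A''\ge0$, $\partial A''=0$, and the support of $A'$ contains no directed cycle. Then $A'_e\le\sum_v|I_v|$. So $A'+\epsilon A''$ is a small positive solution for small $\epsilon>0$.

The graph is connected, so the cone $\mathcal C=\partial([0,\infty)^E)$ spans the hyperplane $\sum I_v=0$. Its relative interior is $\partial((0,\infty)^E)$.

The dual cone consists of the functions on $V$ that do not increase along edges. Decomposing such a function into superlevel sets shows that the dual cone is generated by the constants and the indicator functions of sets $V'$ that no edge enters. So the relative interior of $\mathcal C$ is given by the inequalities in condition 3. ∎

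These inequalities are the quiver stability condition expected from physics [D2].

We now recall some standard deformation theory [K, Ti, To]. The Kuranishi space of a compact Calabi–Yau manifold is smooth, with tangent space $H^{n-1,1}(X)$. Every complex structure near $J_0$ is equivalent to a nearby member of the Kuranishi family, by a diffeomorphism isotopic to the identity.

The holomorphic equation defining $S$ has linearization $[\omega_0]\wedge:H^{n-1,1}\to H^{n,2}$, which is onto by the hard Lefschetz theorem. So $S$ is smooth, with tangent space $H^{n-1,1}_{\rm prim}$. This identification is the derivative of $[\Omega_s]$ modulo $[\Omega_0]$. If $h^{2,0}=0$, then $S$ is the whole Kuranishi space. By Yau's theorem, each $s\in S$ has a Ricci-flat Kähler form in $[\omega_0]$, and it depends smoothly on $s$.

*Proof of Theorem 3.* The angle criterion is necessary by Theorem 1, so assume it holds. If there are edges in both directions, there is $A>0$ with $\partial A=0$. The parameters $(\sigma_0,0,tA)$ then give a regularization.

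Otherwise we may assume that all edges run from $M_1$ to $M_2$. A positive solution of $I=\partial A$ exists exactly when $I_1=-I_2>0$. Normalize the phase of $\Omega$ by $I_1+I_2=0$. The condition then becomes
$$\operatorname{Im}\Big(\int_{M_1}\Omega\Big/\int_{M_2}\Omega\Big)>0 . \tag{9}$$

If $\mathcal R$ is constant, it is real. Then (9) fails for every nearby structure with Kähler class $[\omega_0]$. If $h^{2,0}=0$, it fails for every nearby structure.

If $\mathcal R$ is nonconstant, choose a holomorphic disc through $0$ in $S$ on which it is nonconstant. In a suitable coordinate on the disc, $\mathcal R=\mathcal R(0)+\zeta^m$ for some $m\ge1$. Then (9) holds along the ray $\arg\zeta=\pi/(2m)$. Take the corresponding Calabi–Yau structures, with $h=0$ and $A_e=I_1/|E|$. Theorem 1 gives the required path. ∎

*Proof of Corollary 4(a).* We must show that $\mathcal R$ is nonconstant. Suppose it is constant. Then the real class $\gamma=[M_1]-\mathcal R(0)[M_2]$ annihilates $[\Omega_s]$ for all $s\in S$. It also annihilates $[\omega_0]\wedge H^{n-2}(X)$, since $M_1$ and $M_2$ are Lagrangian. We claim that $\gamma=0$.

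On a torus, $\gamma$ annihilates $g^*\Omega_0$ for $g\in Sp(2n,\mathbb R)$ near the identity, and hence for all $g$ by analyticity. The primitive complex $n$-forms are an irreducible representation of this group, so the forms $g^*\Omega_0$ span them. Thus $\gamma=0$.

On a complete intersection, $b_2=1$, so $[\omega_0]$ is a multiple of the hyperplane class $H$. Consider the real primitive classes that annihilate $[\Omega_s]$ for all nearby complete intersections. By analytic continuation they form a monodromy-invariant subspace, which is proper because $[\Omega_0]\neq0$. Monodromy acts irreducibly on primitive cohomology [V, §3.2.3]; the Picard–Lefschetz proof given there works over $\mathbb R$. So again $\gamma=0$.

The two classes are therefore proportional, which gives
$$(M_1\cdot M_1)(M_2\cdot M_2)=(M_1\cdot M_2)^2=1 .$$
However, $M_1\cdot M_1$ is even. For odd $n$ it is zero. For even $n$ it is congruent modulo $2$ to the value of the Wu class $v_n(X)$ on $M_1$. That class vanishes for a torus. For a complete intersection it is the reduction of a multiple of $H^{n/2}$, and $\int_{M_1}H^{n/2}=0$. This is a contradiction. ∎

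*Proof of Corollary 4(b).* Every double point is an edge. The intersection sign of the ordered pair $(P_0,P_1)$ is the same number $\varepsilon=\pm1$ at every edge, because the set of angles with $q=1$ is connected. The intersection form is skew, so
$$M_v\cdot M=\varepsilon\,(\partial\mathbf 1)_v,\qquad \mathbf 1=(1,\dots,1)\in\mathbb R^E .$$
Hence one of the two primitive classes $\gamma=\pm\mathrm{PD}[M]$ satisfies $\int_{M_v}\gamma=(\partial\mathbf 1)_v$ for all $v$.

The map $(\lambda,s)\mapsto\operatorname{Im}[\lambda\Omega_s]$ from $\mathbb C\times S$ to $H^3_{\rm prim}(X;\mathbb R)$ is a local diffeomorphism at $(1,0)$. Indeed, its derivative is the isomorphism
$$\operatorname{Im}:H^{3,0}\oplus H^{2,1}_{\rm prim}\to H^3_{\rm prim}(X;\mathbb R).$$
So for small $t>0$ we can solve $\operatorname{Im}[\lambda\Omega_s]=\operatorname{Im}[\Omega_0]+t\gamma$.

Multiply $\lambda\Omega_s$ by a positive constant $k_t\to1$ to restore the Calabi–Yau normalization. Then $I=\partial(tk_t\mathbf 1)$, and Theorem 1 gives embedded SL submanifolds converging to $M$. ∎

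The direction $\pm\mathrm{PD}[M]$ is that of the attractor flow [D1]. Since the necks in (b) have equal flux, Joyce's gluing theorem could also be used in the last step.

For an example of nonexistence, the tori $\mathbb R^4/\mathbb Z^4$ and $i\mathbb R^4/i\mathbb Z^4$ in $\mathbb C^4/\mathbb Z[i]^4$ are SL and meet at one point, with $q=2$. Every nearby SL cycle, for every nearby almost Calabi–Yau structure, is again a union of two tori meeting at one point.

We do not know whether $\mathcal R$ can be constant when $n\ge4$, the holonomy is $SU(n)$, and there is a single intersection point. By Theorem 3, this is the only way regularization could fail at a point satisfying the angle criterion.
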